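# The Pierce–Birkhoff conjecture up to an exponent depending only on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Pierce–Birkhoff conjecture is now known to be false, and with it the Connectedness conjecture of Lucas, Madden, Schaub and Spivakovsky. We show that in every dimension both hold up to a fixed exponent. For each $n$ there is an integer $N=N(n)$ such that two points $\alpha,\beta$ of $\operatorname{Sper}\mathbb R[x_1,\dots,x_n]$ lie in the same connected component of $\{g_1\cdots g_s\ne0\}$ whenever no $g_i^N$ belongs to their separating ideal.

It follows that every piecewise polynomial function of class $C^{N-1}$ on $\mathbb R^n$ is a finite sup of infs of polynomials, whatever its degree and its partition. The main step is a local uniformization theorem in which the degrees and values of the new coordinates are controlled by a factor depending only on $n$.

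## Introduction

Throughout, $A=\mathbb R[x_1,\dots,x_n]$.

**Definition 0.1.1.** A function $f:\mathbb R^n\to\mathbb R$ is **piecewise polynomial** if $\mathbb R^n$ is a finite union of closed semi-algebraic sets on each of which $f$ agrees with an element of $A$.

The following conjecture goes back to [BP] and [HI].

**Conjecture 0.1.2 (Pierce–Birkhoff).** Every piecewise polynomial function equals $\sup_i\inf_jf_{ij}$ for finitely many $f_{ij}\in A$.

Mahé [Mah] proved it for $n\le2$. Madden [Mad] reduced it to a question about pairs of points of the real spectrum, for which our reference is [BCR].

**Definition 0.1.3.** For $\alpha,\beta\in\operatorname{Sper}A$, the **separating ideal** $\langle\alpha,\beta\rangle$ is generated by the $a\in A$ with $a(\alpha)\ge0\ge a(\beta)$.

This ideal is convex for $\alpha$. If it is proper, then $\alpha$ and $\beta$ have a common specialization ([Mad]; [LMSS2], §2.1). Conjecture 0.1.2 would follow from the next statement, introduced in [LMSS1].

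**Conjecture 0.1.4 (the Connectedness conjecture).** If $g_1,\dots,g_s\notin\langle\alpha,\beta\rangle$, then $\alpha$ and $\beta$ lie in the same connected component of $\operatorname{Sper}A\setminus\{g_1\cdots g_s=0\}$.

It was proved in the monomial case in [LMSS1], in dimension two in [LMSS2] and [W], and for pairs of height at most two, or of complexity one in dimension three, in [LSS]. Lai and Lim [LL] proved Conjecture 0.1.2 for hyperplane partitions. Lai, Lim and Ren [LLR] then disproved it for $n=30$, and they report further counterexamples down to $n=5$. So Conjecture 0.1.4 fails as well, and one wants to know what survives in arbitrary dimension.

Our main results are the following.

**Theorem 0.1.5.** *For every $n$ there is an integer $N=N(n)$ with the following property. Let $\alpha,\beta\in\operatorname{Sper}A$, and let $g_1,\dots,g_s\in A$ satisfy $g_i^N\notin\langle\alpha,\beta\rangle$. Then $\alpha$ and $\beta$ lie in the same connected component of $\operatorname{Sper}A\setminus\{g_1\cdots g_s=0\}$.*

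Any larger integer has the same property, so we may take $N$ odd.

**Theorem 0.1.6.** *Let $N=N(n)$ be odd and as above, and let $f$ be piecewise polynomial on $\mathbb R^n$.*

1. *If $f$ is of class $C^{N-1}$, then $f=\sup_i\inf_jf_{ij}$ for finitely many $f_{ij}\in A$.*
2. *In all cases, $f=\sup_i\inf_j\big(p_{ij}+q_{ij}^{1/N}\big)$ for finitely many $p_{ij},q_{ij}\in A$.*

The point is that $N$ does not depend on the degrees, on the number of pieces, or on the singularities of the partition. Our $N$ is very large and we do not try to optimize it. We work only over $\mathbb R$, and we do not decide whether $N(3)=1$ is possible.

The paper has three parts. Part 1 concerns a single semi-curvette $\alpha$. We embed an open part of affine space in a torus, by polynomials of controlled degree and value, so that the initial degeneration is smooth at the point determined by $\alpha$. In Part 2 we add a second semi-curvette $\beta$ which gives the same signs to all polynomials of controlled degree and value. A counting argument shows that the degeneration is stable under a subtorus which carries $\alpha$ to $\beta$, and this gives a path. Part 3 deduces the two theorems.

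The plan of connecting $\alpha$ to $\beta$ by a monomial path in suitable new coordinates is that of [LMSS1] and [LMSS2], where the coordinates are approximate roots. Uniformization by re-embedding in a toric variety is Teissier's program [Tei]. Tevelev [Tev] obtained such embeddings in characteristic zero, without the bounds needed here. Our constants come from the theorems of Lech and Skoda. The multiplicity estimate of §1.2 is in the spirit of the zero estimates of transcendence theory [Ph], and the count in §2.1 is in the spirit of Freiman's lemma on sumsets.

## Part 1. Local uniformization with bounds

### 1.1. Notation and Lech's inequality

Let $R$ be the field of real Puiseux series in $t>0$, and let $K=R[\sqrt{-1}]$. Let $\nu$ be the valuation with $\nu(t)=1$. In Parts 1 and 2, $|c|=2^{-\nu(c)}$, and $c\approx c'$ means $|c-c'|<|c|$.

We write $\tau=t^{1/M}$, with $M$ as divisible as needed, and $O=\mathbb C[[\tau]]$. The automorphisms $\sigma:\tau\mapsto c\tau$, for $c\in\mathbb C^*$, act on polynomials in $x$ through their coefficients. The $\Theta^\sigma$ are the **conjugates** of $\Theta$.

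Fix a point $\alpha\in R^n$ whose coordinates are Laurent polynomials in a root of $t$, an integer $\gamma\ge1$, a polynomial $\pi\in A$ and a finite set $G\subset A$. We assume
$$
\nu(x_j(\alpha))\ge-\tfrac12,\qquad \deg\pi\le\gamma=\nu(\pi(\alpha)),\qquad \deg g\le\gamma,\ \ \nu(g(\alpha))\le\gamma\quad(g\in G).\tag{1}
$$

**Terminology.** "Bounded" and $O(\cdot)$ refer to constants depending only on $n$. The constants in the conclusion of a statement may depend on those in its hypotheses. This is harmless, since the only recursion has $n$ steps.

- An element $f\in A$ has **bounded level** if $\deg f\le O(\gamma)$ and $\nu(f(\alpha))\le O(\gamma)$.
- An element of $K[x]$ is **moderate** if its degree is $O(\gamma)$ and its coefficients have value $\ge-O(\gamma)$.
- A positive number is **appreciable** if it is $\ge2^{-O(\gamma)}$.

Put $y_j=tx_j$, so that $\mathbb C[t,y]=\bigoplus_et^e\,\mathbb C[x]_{\le e}$. Let $v$ be a valuation of $\mathbb C[x]$ over $\mathbb C$, with values in $\mathbb R\cup\{\infty\}$, such that $v(x_j)\ge-\frac12$. For $\lambda\ge0$ set
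$$
P_\lambda(v)=\bigoplus_e\,t^e\{h\mid\deg h\le e,\ e+v(h)\ge\lambda\}.
$$
This ideal contains all forms of degree $\ge2\lambda$. We have $P_\lambda(v)P_\mu(v)\subset P_{\lambda+\mu}(v)$ and $(P_{\lambda+1}(v):t)=P_\lambda(v)$. Comparing the kernel and the cokernel of $t$ on $\mathbb C[t,y]/P_{\lambda+1}(v)$ gives
$$
\dim P_\lambda(v)/P_{\lambda+1}(v)=\dim\mathbb C[t,y]/(t,P_{\lambda+1}(v)).\tag{2}
$$

Let $P=P_\gamma(v)$ for $v(h)=\nu(h(\alpha))$. Let $J$ be the image of $P$ in $\mathbb C[y]$, and let $\ell=\dim\mathbb C[y]/J$. By (2) with $\lambda=\gamma-1$, there are $b_1,\dots,b_\ell\in A$ of degree $\le2\gamma$ whose values $\nu(b_i(\alpha))$ are distinct and less than $\gamma$.

Lech's inequality [Le] bounds the multiplicity of $J$ by $e(J)\le n!\,\ell$. Choose $\psi_1,\dots,\psi_n\in P$ whose images generate a reduction of $J\,\mathbb C[[y]]$. This parameter ideal has colength $e(J)$. Hence
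$$
\dim\mathbb C[y]/J^m\le\binom{m+n-1}{n}e(J)\le(m+n)^n\ell.\tag{3}
$$

Choose finitely many generators $t^eh$ of $P$ with $h\in A$. Let $\mathcal F_0$ consist of:

- $\pi$, the elements of $G$, and $b_1,\dots,b_\ell$;
- the $x_j+c_j$, with $c_j\in\mathbb R$ chosen so that $\nu(x_j(\alpha)+c_j)\le0$;
- the $\pi+h^2$, for the generators $t^eh$ with $e<\gamma/2$.

All of these have bounded level, and the last ones have value $\gamma$ at $\alpha$. By considering separately the generators with $e\ge\gamma/2$ and those with $e<\gamma/2$, we get:
$$
\text{if } v(x_j)\ge-\tfrac12,\ v(\pi)\ge\gamma\text{ and all }v(\pi+h^2)\ge\gamma,\text{ then }P\subset P_{\gamma/4}(v).\tag{4}
$$

### 1.2. Charts and a multiplicity estimate

**Definition 1.2.1.** A **chart** consists of $u_1,\dots,u_n\in\mathbb C((\tau))[x]$ and series $x_j(u)\in O[[u]][1/\tau]$ with $u_i(x(u))=u_i$.

A chart identifies the open unit polydisc with a subset of $K^n$. The **norm** $\|\Theta\|$ of a polynomial is the largest absolute value of a coefficient of $\Theta(x(u))$. It is multiplicative. The **reduction** $\overline\Theta\in\mathbb C[[u]]$ is the coefficient of the lowest power of $\tau$ in this series.

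**Lemma 1.2.2.** *Consider a chart and a number $0<\eta<1$ with $\|f/f(\alpha)-1\|\le\eta$ for all $f\in\mathcal F_0$. Let $\Theta_1,\dots,\Theta_n$ be moderate, with $\|\Theta_j\|=1$ and $\|\Theta_j^\sigma\|\le\eta^{-L}$ for all $\sigma$, where $L$ is a bounded integer. If $\mu=\dim\mathbb C[[u]]/(\overline\Theta_1,\dots,\overline\Theta_n)$ is finite, then it is bounded.*

Proof: The values of the $b_i$ are distinct. So there are $\sigma_1,\dots,\sigma_\ell$ for which the matrix $\big(\sigma_k(b_i(\alpha))/b_i(\alpha)\big)$ is invertible over $O$. Let $\|\cdot\|_k$ be the norm of the chart conjugated by $\sigma_k$. Inverting the matrix gives $O$-linear combinations $E_k$ of the $b_i/b_i(\alpha)$ with
$$\|E_k-\delta_{kk'}\|_{k'}\le\eta.$$
In particular the $\ell$ conjugate charts are disjoint.

The polynomials $H_j=\sum_kE_k^{L+1}\Theta_j^{\sigma_k}$ are moderate. On each of the $\ell$ charts, $H_j$ has norm $1$ and reduction $\overline\Theta_j$. Choose a bounded integer $L'$ with $t^{L'\gamma}H_j\in\tau O[y]$. Put $m=4L'+1$ and
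$$\Phi_j=t^{L'\gamma}H_j+\psi_j^m.$$

The ring $O[[y]]/(\Phi_1,\dots,\Phi_n)$ is free over $O$ of rank $m^ne(J)$. This is the number of common zeros of the $\Phi_j$ in the polydisc $|y|<1$, counted with multiplicity.

By (4), $\|\psi_j^m\|_k<|t|^{L'\gamma}$. So $\Phi_j$ has reduction $\overline\Theta_j$ on each of the $\ell$ charts, and each chart contains $\mu$ common zeros. The charts lie in $|y|<1$. Hence $\ell\mu\le m^ne(J)\le m^nn!\,\ell$. $\Box$

We now introduce the charts to which this will be applied.

**Definition 1.2.3.** A **frame of rank $r$**, where $0\le r\le n$, consists of $Q_1,\dots,Q_n\in A$ of bounded level such that $\Delta=\det(\partial Q_i/\partial x_j)$ does not vanish at $\alpha$. Put $U_j=Q_j/Q_j(\alpha)-1$. For $0<\kappa,\rho\le1$, the **size** of a term $cU^m$ is
$$|c|\,\kappa^{m_1+\dots+m_r}\rho^{m_{r+1}+\dots+m_n}.$$
Let $\|\Theta\|_{\kappa,\rho}$ be the supremum of the sizes of the terms of the Taylor series of $\Theta$ at $\alpha$. The pair $(\kappa,\rho)$ is **admissible** if
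$$\|f/f(\alpha)-1\|_{\kappa,\rho}\le\rho\qquad\text{for all }f\in\mathcal F_0.$$

Let $(\kappa,\rho)$ be admissible, with $\rho\le\kappa$ and $\rho$ appreciable. We record three facts.

(a) Suppose $\kappa,\rho\in|K^*|$. Put $u_j=(Q_j-Q_j(\alpha))/\tau^{q_j}$, where $|\tau^{q_j}/Q_j(\alpha)|$ equals $\kappa$ for $j\le r$ and $\rho$ for $j>r$. This is a chart with norm $\|\cdot\|_{\kappa,\rho}$. The $u_j$ are moderate elements of $\mathbb R[\tau^{\pm1}][x]$, and $\|u_j^\sigma\|\le\rho^{-1}$. We write $u'=(u_1,\dots,u_r)$ and $u''=(u_{r+1},\dots,u_n)$.

(b) We have $\Delta\cdot\det(\partial x/\partial U)=\prod Q_j(\alpha)$, and the second factor has norm at most $2^{n/2}\rho^{-n}$. So $\|\Delta\|_{\kappa,\rho}=|\Delta(\alpha)|$, and this number is appreciable.

(c) If $a\in\mathbb C[x]$ has degree $O(\gamma)$ and the multi-index $m$ is bounded, then
$$a_{(m)}=\Delta^{2|m|}\,\partial^ma/\partial Q^m$$
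is an element of $\mathbb C[x]$ of degree $O(\gamma)$.

**Corollary 1.2.4.** *Let $(\kappa,\rho)$ be admissible, with $\rho\le\kappa$ and $\rho$ appreciable. If $a\in\mathbb C[x]$ has degree $O(\gamma)$ and $\|a\|_{\kappa,\rho}$ is appreciable, then this norm is attained by a term of bounded degree.*

Proof: For $\lambda<1$ close to $1$, choose $\kappa'\in[\lambda^2\kappa,\lambda\kappa]$ and $\rho'\in[\lambda^2\rho,\lambda\rho]$ in $|K^*|$. The chart with these radii satisfies the hypothesis of Lemma 1.2.2 with $\eta=\lambda\rho$, and on it $\|u_j^\sigma\|\le\eta^{-2}$. Apply the lemma to $n-1$ general linear forms in $u$ and to $a$, normalized by a power of $\tau$. It shows that $\overline a$ has bounded order at the origin. So $\|a\|_{\kappa',\rho'}$ is attained in bounded degree. Now let $\lambda\to1$. $\Box$

### 1.3. Regular forms and analytic continuation

Fix a chart as in (a). Let $S=\mathbb C[\tau,y]$ and $B=S[u_1,\dots,u_n]\subset S[1/\tau]$, and let $\widetilde B$ be the normalization of $B$. Put $\widetilde\Delta=\det(\partial u_i/\partial y_j)$. This is $\Delta$ times a power of $\tau$. Since $\|y_j\|<1$, we have $\|\widetilde\Delta\|\ge1$.

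Expansion in the chart maps $\widetilde B$ into the normal ring $O[[u]]$. Let $\mathfrak p$ be the preimage of the maximal ideal. The completion of $\widetilde B_{\mathfrak p}$ is a domain of dimension $n+1$ which maps onto $O[[u]]$, so it equals $O[[u]]$. Let $E$ be the component of $\{\tau=0\}\subset\operatorname{Spec}\widetilde B$ through $\mathfrak p$. It has multiplicity one, and it defines the norm of the chart.

Let $\mathcal M$ be the set of $\theta\in S[1/\tau]$ such that $\theta\,d\tau\wedge dy_1\wedge\dots\wedge dy_n$ is regular on a resolution of singularities of $\operatorname{Spec}B$. This is a $\widetilde B$-module containing $\widetilde\Delta$. For $\theta\in\mathcal M$ we have $\theta/\widetilde\Delta\in O[[u]]$.

Choose an integer $d\ge0$ with $d/M=O(\gamma)$ and $\tau^du_j\in S$. Put $\mathfrak a=\tau^d(1,u_1,\dots,u_n)S$, and write $\mathcal J$ for multiplier ideals. Since $\dim S=n+1$, Skoda's theorem ([La], Theorem 9.6.21) says that $\mathcal J(\mathfrak a^k)=\mathfrak a^{k-n}\mathcal J(\mathfrak a^n)$ for $k\ge n$.

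**Lemma 1.3.1.** *The $B$-module $\mathcal M$ is generated by $\mathcal M_0=\tau^{-dn}\mathcal J(\mathfrak a^n)$. Every $\theta\in\mathcal M_0$ satisfies $\|\theta^\sigma\|\le\rho^{-n}\|\widetilde\Delta\|$ for all $\sigma$.*

Proof: Take a log resolution $Y$ of $\mathfrak a$, with $\mathfrak a\mathcal O_Y=\mathcal O_Y(-Z)$. The complement of the effective divisor $\operatorname{div}(\tau^d)-Z$ is a resolution of $\operatorname{Spec}B$. Hence $\mathcal M=\bigcup_k\tau^{-dk}\mathcal J(\mathfrak a^k)$, and Skoda's theorem gives the first assertion.

Each $\sigma$ is an automorphism of $S$, so $\theta^\sigma\in\tau^{-dn}\mathcal J((\mathfrak a^\sigma)^n)$. The defining inequality of this multiplier ideal along $E$ reads
$$\|\theta^\sigma/\widetilde\Delta\|\le\max(1,\|u_1^\sigma\|,\dots,\|u_n^\sigma\|)^n.\qquad\Box$$

**Remark 1.3.2.** An element of $\mathcal M_0$ is a finite sum of components $\tau^{q-dn}h$, with $q\ge0$ and $h\in\mathbb C[x]$ of degree $\le q/M$. The components with $q>2dn$ have norm $<1$, and absolute value $<1$ at every point where all $\nu(x_j)\ge-\frac12$. The other components are moderate.

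**Lemma 1.3.3.** *Suppose that $\theta/\widetilde\Delta\bmod\tau$ is a polynomial in $u$ for every $\theta\in\mathcal M_0$. Then the series $x_j(u)$ converge on a polydisc of radius greater than $1$.*

Proof: The elements of $B$ reduce to polynomials modulo $\tau$, so the hypothesis extends to $\mathcal M$. Since $\widetilde B\widetilde\Delta\subset\mathcal M$, the image of $\widetilde B$ in $\mathbb C[[u]]$ is $\mathbb C[u]$. Thus $E\cong\mathbb A^n$.

We claim that $E$ meets no other component of $\{\tau=0\}$. Otherwise let $\zeta$ be a generic point of its intersection with the union of the others. Grothendieck's connectedness theorem ([SGA2], XIII, 2.1) says that a hypersurface in a complete local domain of dimension $\ge3$ has connected punctured spectrum. It forces $\dim\widetilde B_\zeta=2$.

Take a log resolution of $(\operatorname{Spec}\widetilde B,\tau)$ which is an isomorphism off $\tau=0$, and let $Y$ be its localization over $\zeta$. Write the reduced divisor of $\tau$ on $Y$ as $E'+D$, where $E'$ is the strict transform of $E$. This divisor is connected, and $E'$ meets $D$ transversally at a single point. So $D$ is connected.

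The curve $D$ has a non-exceptional component. So no non-zero function on $D$ is supported on the closed fibre, and $H^1(D,\omega_D)=0$ by duality. Also $H^1(Y,\omega_Y)=0$ by the Grauert–Riemenschneider theorem. Hence $H^1(Y,\omega_Y(D))=0$, and the residue map
$$H^0(Y,\omega_Y(E'+D))\longrightarrow H^0(E',\omega_{E'}(D))$$
is surjective. So some logarithmic form $\theta\,\frac{d\tau}\tau\wedge dy$ has a residue on $E$ with a pole at $\zeta$. Its product with $\tau$ is regular, so $\theta\in\mathcal M_\zeta$. But then its residue $(\theta/\widetilde\Delta)|_E\,du$ is regular at $\zeta$. This contradiction proves the claim.

The ring $\widetilde B/\tau\widetilde B$ has no embedded primes, so $\mathbb C[u]$ is a direct factor of it. The corresponding factor of the $\tau$-adic completion of $\widetilde B$ is the ring $O\langle u\rangle$ of restricted power series. Therefore the $x_j(u)$ converge on the closed unit polydisc.

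They solve the polynomial system $u_i(x)=u_i$ with invertible Jacobian. A sufficiently long truncation is still a good approximate solution on a slightly larger polydisc, and Newton's method extends the solution to that polydisc. $\Box$

### 1.4. The obstruction to enlarging a chart

We show that when a chart cannot be enlarged, this is detected by a polynomial with constant coefficients and of controlled degree and norm.

**Proposition 1.4.1.** *Consider a frame of rank $r<n$ for which some pair $(1,\rho_0)$ is admissible. Let $(\kappa,\rho)$ be admissible, with $\kappa,\rho\in|K^*|$, $\rho<\kappa<1$ and $\rho$ appreciable. Suppose that $(\kappa,\rho')$ is not admissible for any $\rho'>\rho$. Then there is $a\in A$, of degree $O(\gamma)$ and appreciable norm, whose reduction involves $u''$.*

Proof: Assume the contrary. The chart is real, so taking real and imaginary parts gives:

(H) if $a\in\mathbb C[x]$ has degree $O(\gamma)$ and appreciable norm, then $\overline a$ does not involve $u''$.

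The constants for which we use (H) are determined by those in the hypotheses.

Since $(1,\rho_0)$ is admissible and $\kappa<1$, the coefficient of each monomial in $u''$, in the expansion of any polynomial, converges for $|u'|\le1$. So all reductions lie in $\mathbb C[u'][[u'']]$, and we may translate $u'$ by a vector of $\mathbb C^r$ without changing norms. By (H), and since $\|\Delta\|_{1,\rho_0}=|\Delta(\alpha)|$, the reduction $\overline\Delta$ is constant.

**Claim.** *If $\Theta\in\mathbb C[\tau^{\pm1}][x]$ is moderate, $\|\Theta\|=1$ and $\|\Theta^\sigma\|\le\rho^{-n}$ for all $\sigma$, then $\overline\Theta$ is a polynomial.*

Proof of Claim: Write $\Theta=\sum\theta_q$ with $\theta_q\in\tau^q\mathbb C[x]$. Each $\theta_q$ is a $\mathbb C$-linear combination of conjugates of $\Theta$, so $\|\theta_q\|\le\rho^{-n}$.

Restrict to the line $u=(u_0',zu_0'')$, where $(u_0',u_0'')\in\mathbb C^n$ is general. Let $W\subset O[[z]][1/\tau]$ be the $O$-module generated by the restrictions of the $\theta_q$. By the theory of elementary divisors, $W$ has a basis $e_0,e_1,\dots$ with non-increasing norms and linearly independent reductions.

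*Step 1. There is a bounded $m$ such that no element of $W$ of norm $1$ has reduction $z^m$.*

Such an element is the restriction of some $\Theta'=\sum c_q\theta_q$ with $c_q\in O$. Form a thin chart around the line. Its coordinates are $z$ and $n-1$ affine equations of the line, each divided by a power of $\tau$ of absolute value $\rho^{n+1}$. On this chart $\Theta'$ has norm $1$ and reduction $z^m$. Lemma 1.2.2, applied to $\Theta'$ and these $n-1$ coordinates with $\eta=\rho$ and $L=n+2$, bounds $m$.

*Step 2. If $j\le m$ and $\|e_j\|\ge1$, then $\overline e_0,\dots,\overline e_j$ span the polynomials in $z$ of degree $\le j$.*

The Wronskian along the line of $j+1$ of the $\theta_q$ is the restriction of a sum $\sum_\mu(u_0'')^\mu\Phi_\mu$. By (c), each $\Phi_\mu$ has the form $c\,a/\Delta^k$, where $\nu(c)\ge-O(\gamma)$, $k$ is bounded, and $a\in\mathbb C[x]$ has degree $O(\gamma)$. If $\|\Phi_\mu\|\ge1$, then $\|a\|$ is appreciable, and $\overline\Phi_\mu\in\mathbb C[u']$ by (H). Since the line is general, each of these Wronskians either has norm $<1$ or has constant reduction.

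All of them have norm at most $\prod_{i\le j}\|e_i\|$. The Wronskian of $e_0,\dots,e_j$ is an $O$-linear combination of them. Its norm is exactly $\prod_{i\le j}\|e_i\|\ge1$, and its reduction is the Wronskian of $\overline e_0,\dots,\overline e_j$. So the latter is a non-zero constant. By induction on $j$, it is a constant multiple of the $j$-th derivative of $\overline e_j$. This proves Step 2.

By Steps 1 and 2, $\|e_j\|<1$ for $j\ge m$. So the restriction of $\overline\Theta$ to the line is a polynomial of degree $<m$. The line being general, $\overline\Theta$ has degree $<m$ in $u''$. The Claim is proved.

By Lemma 1.3.1 and Remark 1.3.2, the Claim gives the hypothesis of Lemma 1.3.3. So the expansions of all polynomials converge on a larger polydisc.

Let $f\in\mathcal F_0$. Suppose that a term of $f/f(\alpha)-1$ of degree $\ge2$ in $u''$ had size $\rho$. Then $\Delta^2\,\partial f/\partial Q_j$ would violate (H) for some $j>r$. So all these terms have size $<\rho$. By the convergence just proved, this remains true when $\rho$ is slightly increased. The terms of degree $\le1$ in $u''$ grow at most in proportion to $\rho$. Hence some pair $(\kappa,\rho')$ with $\rho'>\rho$ is admissible, a contradiction. $\Box$

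### 1.5. Construction of coordinates

**Proposition 1.5.1.** *There is a frame of rank $n$ for which $(1,1)$ is admissible.*

Proof: By induction on $r$, we construct a frame of rank $r$ and an admissible pair $(1,\rho_0)$ with $\rho_0$ appreciable. For $r=n$ this gives the proposition.

For $r=0$, choose $Q_1,\dots,Q_n\in\mathcal F_0$ maximizing $|\Delta(\alpha)/\prod Q_j(\alpha)|$. The choice $Q_j=x_j+c_j$ shows that the maximum is at least $2^{-n/2}$, so $|\Delta(\alpha)|$ is appreciable. For $f\in\mathcal F_0$, Cramer's rule shows that the linear coefficients of $f/f(\alpha)$ have absolute value $\le1$. By the inverse function theorem, its coefficients of degree $k$ have absolute value at most $2^{O(\gamma)k}$. So some appreciable $\rho_0$ works.

Suppose that a frame of rank $r<n$ has been constructed. Let $\rho(\kappa)$ be the largest $\rho\le1$ for which $(\kappa,\rho)$ is admissible. For $\rho\ge\rho_0$, only the terms of degree $\ge2$ in $U_{r+1},\dots,U_n$ impose conditions. As $\kappa$ increases to $1$, $\rho(\kappa)$ decreases to $\rho_1=\rho(1)\ge\rho_0$. If $\rho_1=1$, we regard the frame as having rank $n$ and are done. Otherwise take $\kappa<1$ in $|K^*|$ close to $1$, so that $\rho(\kappa)<\kappa$.

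*The number $\rho(\kappa)$ lies in $|K^*|$.* This is clear if one of the terms just mentioned has size exactly $\rho(\kappa)$. If none does, then $\rho(\kappa)$ is the radius of convergence of some $f\in\mathcal F_0$ in the last $n-r$ variables. It is then the radius of convergence of the restriction of $f$ to a very general line of the kind used in §1.4, and this restriction is an algebraic power series in one variable.

Such a series cannot have a finite radius of convergence outside $|K^*|$. Indeed, its minimal equation would define a finite étale cover of a thin annulus around that radius, with a section over the inner part. In residue characteristic zero such a cover is a disjoint union of Kummer covers ([Be], §6.3). So the section, and with it the series, would extend across that radius.

*A polynomial with a dominant linear term.* Proposition 1.4.1 now gives $a\in A$ and $j>r$ with $\partial\overline a/\partial u_j\ne0$. Apply Corollary 1.2.4 to $\Delta^2\,\partial a/\partial Q_j$. It shows that $\|a\|_{\kappa,\rho(\kappa)}$ is attained by a term $cU^m$ of bounded degree with $m_j>0$.

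If $\kappa$ is close enough to $1$, the same term attains $\|a\|_{1,\rho_1}$. Indeed, this norm is appreciable, so it too is attained in bounded degree. The Taylor coefficients of the elements of $A$ lie in one discretely valued field. So the ratios of the sizes at $(1,\rho_1)$ of two terms of bounded degree lie in a closed discrete subset of $\mathbb R_{>0}$, independent of $a$ and $\kappa$. A ratio greater than $1$ therefore stays greater than $1$ at $(\kappa,\rho(\kappa))$.

Let $m'$ be $m$ with $m_j$ lowered by one. Then $h=\Delta$ or $h=a_{(m')}$ has the property that $\|h\|_{1,\rho_1}$ is appreciable and is attained by its linear term in $U_j$.

*The new frame.* Choose a bounded $L$ with $|\pi(\alpha)|^L<\|h\|_{1,\rho_1}$. Put $Q=h$ if $|h(\alpha)|\ge|\pi(\alpha)|^L$, and $Q=h+\pi^L$ otherwise. Then $Q$ has bounded level, and its norm is attained by its term $c'U_j$.

By the inverse function theorem, replacing the variable $U_j$ by $(Q-Q(\alpha))/c'$ preserves $\|\cdot\|_{1,\rho_1}$. In terms of the variable $Q/Q(\alpha)-1$, the corresponding radius is $\|Q\|_{1,\rho_1}/|Q(\alpha)|\ge1$. Lowering it to $1$ can only decrease norms. So we replace $Q_j$ by $Q$ and move it to position $r+1$. This gives a frame of rank $r+1$ for which $(1,\rho_1)$ is admissible. $\Box$

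### 1.6. The uniformization theorem

Fix a frame as in Proposition 1.5.1. Let $\mathcal F\subset A$ be a finite set containing $\mathcal F_0$, the $Q_j$ and $\Delta$. The map $F=(f)_{f\in\mathcal F}$ identifies $\{x\in\mathbb C^n\mid\prod_{f\in\mathcal F}f(x)\ne0\}$ with a closed subvariety $X$ of the torus $(\mathbb C^*)^{\mathcal F}$.

For $w\in\mathbb Q^{\mathcal F}$, the **initial degeneration** $X_w$ is the fibre at $\tau=0$ of the closure of $t^{-w}X$ in the torus over $\mathbb C[\tau]$.

**Definition 1.6.1.** A point $z\approx\xi t^w$ of $(K^*)^{\mathcal F}$, where $\xi\in(\mathbb C^*)^{\mathcal F}$, is **simple** if $\xi\in X_w$ and the projection of $X_w$ to the coordinates $Q_1,\dots,Q_n$ is étale at $\xi$.

If $z$ is simple, Hensel's lemma shows that
$$
\text{there is exactly one }x\in K^n\text{ with }F(x)\approx z\text{ and }Q_j(x)=z_{Q_j}\text{ for all }j.\tag{5}
$$

**Theorem 1.6.2.** *The set $\mathcal F$ can be chosen so that its elements have bounded level and $F(\alpha)$ is simple.*

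Proof: Use the chart with $\kappa=\rho=1$ and the notation of §1.3. The ideal $\mathfrak a$ is generated by $\tau^d$ and the $\tau^dt^{-\nu(Q_j(\alpha))}Q_j$. So it is stable under all $\sigma$ and under complex conjugation. Hence $\mathcal M$ has finitely many generators $\theta=\tau^{q-dn}h$ with $h\in A$.

We choose $\mathcal F$ so that every $\alpha^*\in K^n$ with $F(\alpha^*)\approx F(\alpha)$ satisfies
$$
|\theta(\alpha^*)-\theta(\alpha)|<\|\widetilde\Delta\|\tag{6}
$$
for each generator. Take a bounded $L$ with $|\pi(\alpha)|^L\le|\tau|^{dn}$. There are three cases.

- If $q>2dn$, then (6) holds by Remark 1.3.2.
- If $q\le2dn$ and $\|h\|<|\pi(\alpha)|^L$, we put $\pi^L+h$ in $\mathcal F$. Then $|h(\alpha^*)|<|\pi(\alpha)|^L$, which gives (6).
- Otherwise $\|h\|$ is attained by a term $cU^m$ of bounded degree, by Corollary 1.2.4. We put $h^*=Q^mh_{(m)}$ and $h^*\pm\Delta^{2|m|}h$ in $\mathcal F$, with the sign chosen to avoid cancellation at $\alpha$. Since $|h^*(\alpha)|=|\Delta(\alpha)|^{2|m|}\|h\|$, we get $|h(\alpha^*)-h(\alpha)|<\|h\|$, which gives (6).

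Every $f\in\mathcal F$ has bounded level and satisfies $\|f\|=|f(\alpha)|$.

The elements of $B$ have the same residues at $\alpha^*$ as at $\alpha$, so (6) extends to all of $\mathcal M$. Applying it to $\widetilde B\widetilde\Delta$, we see that the elements of $\widetilde B$ have the same residues at $\alpha^*$ as at $\alpha$. Thus $\alpha^*$ is centered at $\mathfrak p$, and so it lies in the chart.

Write $F(\alpha)\approx\xi t^w$, and let $B'=\mathbb C[\tau][(t^{-w_f}f)^{\pm1}]_{f\in\mathcal F}$. This is a subring of $O[[u]]$, and $X_w=\operatorname{Spec}B'/\tau B'$. As in §1.3, the chart determines a point $\mathfrak p'$ of the normalization of $B'$, with completed local ring $O[[u]]$.

Every point of the normalization above $\xi$ is the center of some $\alpha^*$ as above, so it equals $\mathfrak p'$. The maximal ideal at $\mathfrak p'$ is generated by the elements $\tau,u_1,\dots,u_n$ of $B'$. By Nakayama's lemma the normalization is an isomorphism over $\xi$. So the completed local ring of $X_w$ at $\xi$ is $\mathbb C[[u]]$. $\Box$

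## Part 2. A torus action and connectedness

### 2.1. Invariance of the initial degenerations

Keep the assumptions (1), and take $\mathcal F$ as in Theorem 1.6.2. Let $L=L(n)$ be an integer such that $\deg f\le L\gamma$ and $\nu(f(\alpha))\le L\gamma$ for all $f\in\mathcal F$. Choose an integer $k\ge L$ with
$$
\Big\lfloor\frac{k}{3n+3}\Big\rfloor^{n+1}>(8kL+4+n)^n,\tag{7}
$$
and put $N_0=kL$. This depends only on $n$.

Let $\beta\in R^n$ satisfy $\nu(x_j(\beta))\ge-\frac12$ and $\nu(\pi(\beta))=\gamma$, together with:

$(*)$ every $a\in A$ with $\deg a\le N_0\gamma$ and $\nu(a(\alpha))\le N_0\gamma$ has the same non-zero sign at $\alpha$ and at $\beta$.

Write $F(\alpha)\approx\xi_\alpha t^{w_\alpha}$ and $F(\beta)\approx\xi_\beta t^{w_\beta}$. A monomial in the elements of $\mathcal F$ is **short** if it has degree $\le k$. Apply $(*)$ to $\mu-c\mu'$, for short monomials $\mu,\mu'$ and $c\in\mathbb R$. It shows that $\mu/\mu'$ has the same limit, as $t\to0^+$, at $\alpha$ and at $\beta$.

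Let $T$ be the identity component of the subgroup of $(\mathbb C^*)^{\mathcal F}$ defined by the equations $\mu=\mu'$, for all pairs of short monomials of equal $w_\alpha$-weight. The point $\xi_\beta/\xi_\alpha$ is positive and satisfies these equations, so it lies in $T$. The vector $w_\beta-w_\alpha$ is a rational cocharacter of $T$.

Let $w$ be a rational point of the segment $[w_\alpha,w_\beta]$. The $w$-weights of the short monomials are ordered in the same way as their $w_\alpha$-weights, with the same ties. In particular:

- the $b_i$ have distinct weights;
- $\pi$ and the $\pi+h^2$ have weight $\gamma$;
- every $f\in\mathcal F$ has weight $\le L\gamma$.

Also, the $x_j+c_j$ have weight $\ge-\frac12$, since this holds at both ends of the segment.

**Proposition 2.1.1.** *Every irreducible component $Z$ of $X_w$ is stable under $T$.*

Proof: For $\omega\in\mathbb Q$, let $V_\omega$ be the span of the restrictions to $Z$ of the short monomials of weight $\omega$. We estimate $H=\sum_\omega\dim V_\omega$ in two ways.

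A divisor above $Z$, in the normalization of the closure of $t^{-w}X$, gives a valuation $v$ with $v(t)=1$ and $v(f)=w_f$. A linear combination of monomials of weight $\omega$ has $v$-value $\omega$ if it does not vanish on $Z$.

Put $\lambda=2kL\gamma$. For each $\omega$, choose short monomials giving a basis of $V_\omega$, and multiply them by $t^e$, where $e=\lceil\lambda-\omega\rceil\ge kL\gamma$. Their degree in $x$ is at most $e$. So we obtain $H$ linearly independent elements of $P_\lambda(v)/P_{\lambda+1}(v)$. By (4), $P^{8kL+4}\subset P_{\lambda+1}(v)$. Hence (2) and (3) give
$$
H\le(8kL+4+n)^n\ell.\tag{8}
$$

Suppose that $Z$ is not stable under $T$. Since $\dim Z=n$, the closure $Z'$ of $TZ$ is irreducible of dimension $r\ge n+1$. Short monomials of equal weight define the same character of $T$. So they satisfy the same linear relations on $Z'$ as on $Z$.

Choose a transcendence basis of $\mathbb C(Z')$ among the coordinates, and extend the corresponding lexicographic valuation. We get a valuation $v'$ of $\mathbb C(Z')$ such that the values of the coordinates span $\mathbb Q^r$. Choose coordinates $f_1,\dots,f_r$ for which the determinant of $v'(f_1),\dots,v'(f_r)$ has the largest possible modulus. By Cramer's rule, the value of every coordinate has all its entries in $[-1,1]$ with respect to this basis.

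Consider the short monomials
$$
b_i\,f_1^{3m_1}\cdots f_{n+1}^{3m_{n+1}},\qquad1\le i\le\ell,\quad0\le m_j<\Big\lfloor\frac k{3n+3}\Big\rfloor.
$$
If two of them have the same $v'$-value, they have the same exponents $m_j$. If they also have the same weight, they have the same index $i$. So those of any given weight are linearly independent on $Z'$. Hence $H\ge\lfloor k/(3n+3)\rfloor^{n+1}\ell$, contrary to (7) and (8). $\Box$

**Corollary 2.1.2.** *If $w$ is a rational point of $[w_\alpha,w_\beta]$ and $\xi\in T\xi_\alpha$, then every $z\approx\xi t^w$ is simple.*

Proof: Put $\delta=w_\beta-w_\alpha$. The scheme $X_w$ is constant on the relatively open cones of a finite rational fan. For small rational $\epsilon>0$, the scheme $X_{w\pm\epsilon\delta}$ is the initial degeneration of $X_w$ along $\pm\delta$ ([MS], §§2.4–2.6).

By Proposition 2.1.1, this degeneration leaves each component of $X_w$ unchanged. So it leaves the fundamental cycle unchanged ([F], Lemma 1.7.2). Hence the cycle of $X_w$ is constant along the segment, and it is $T$-invariant.

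By Theorem 1.6.2, exactly one component of $X_w$ passes through $\xi$. It has multiplicity one, and with its reduced structure it is étale at $\xi$ over the coordinates $Q_j$. It remains to see that $X_w$ is reduced at $\xi$. This is Hironaka's lemma ([EGA], 5.12.8): in a local domain essentially of finite type over a field, a principal divisor which is irreducible and generically reduced, and whose reduction is normal, is reduced. $\Box$

### 2.2. A path from $\alpha$ to $\beta$

**Theorem 2.2.1.** *Under the assumptions of §2.1, there is a continuous semi-algebraic path in $R^n$ from $\alpha$ to $\beta$ on which no element of $G$ vanishes.*

Proof: Join $F(\alpha)$ to $F(\beta)$ in $(R^*)^{\mathcal F}$ by four semi-algebraic paths:

1. the segment from $F(\alpha)$ to $\xi_\alpha t^{w_\alpha}$;
2. the points $c\,\xi_\alpha t^{w_\alpha}$, where $c$ runs over the extension to $R$ of a semi-algebraic path from $1$ to $\xi_\beta/\xi_\alpha$ in the positive real part of $T$;
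3. the points $\xi_\beta t^{w_\alpha}q^{\,w_\beta-w_\alpha}$, where $q\in R$ decreases from $1$ to $t$;
4. the segment from $\xi_\beta t^{w_\beta}$ to $F(\beta)$.

By Corollary 2.1.2, every point $z$ of this path is simple. Let $x(z)$ be the point given by (5). It is real, by uniqueness.

Among the finitely many real solutions of $Q_j(x)=z_{Q_j}$, $\Delta(x)\ne0$, the point $x(z)$ is the only one minimizing $\sum_f(f(x)/z_f-1)^2$. So $x(z)$ is a semi-algebraic function of $z$. It is continuous by the inverse function theorem and the uniqueness in (5). It runs from $\alpha$ to $\beta$, and no element of $\mathcal F\supset G$ vanishes along it. $\Box$

## Part 3. Proofs of the main theorems

From now on, $|\cdot|$ denotes the absolute value in an ordered field. For a semi-algebraic set $U\subset\mathbb R^n$, we write $\widetilde U$ for the corresponding subset of $\operatorname{Sper}A$, and $U_R$ for its extension to $R^n$.

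### 3.1. The connectedness theorem

**Lemma 3.1.1.** *Let $\alpha\in\widetilde U$, and let $V\subset A$ be a finite-dimensional subspace. There is $\alpha'\in U_R$ at which every element of $V$ has the same sign as at $\alpha$.*

Proof: A finite-dimensional totally ordered real vector space is ordered lexicographically. So $V$ has a basis consisting of elements $e_1,\dots,e_m$ that are positive at $\alpha$, each infinitesimal relative to the preceding one, and of elements $e_i'$ vanishing at $\alpha$. For every real $\epsilon>0$, the system
$$x\in U,\qquad e_i'=0,\qquad e_i>0,\qquad e_{i+1}<\epsilon e_i$$
holds at $\alpha$, so it has a real solution. By Tarski's principle it has a solution in $R^n$ for $\epsilon=t$. This solution has the required signs. $\Box$

Proof of Theorem 0.1.5: Take any $N\ge2N_0+2$. The connected components of $\operatorname{Sper}A\setminus\{g_1\cdots g_s=0\}$ are the sets $\widetilde U$, where $U$ is a component of $\mathbb R^n\setminus\{g_1\cdots g_s=0\}$ ([BCR], 7.5.1).

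We may assume $s\ge1$. Then $\langle\alpha,\beta\rangle\ne A$, so $\alpha$ and $\beta$ have a common specialization $\varepsilon$. If no $g_i$ vanishes at $\varepsilon$, the connected set $\{\alpha,\beta,\varepsilon\}$ suffices.

Otherwise let $\pi=g_i^2$, with $i$ chosen so that $|g_i(\alpha)|$ is minimal. Then $\pi$ vanishes at $\varepsilon$. Hence
$$
0<\pi\quad\text{and}\quad a\pi<1\qquad\text{at }\alpha\text{ and at }\beta,\text{ for all }a\in A.\tag{9}
$$

Let $\gamma\ge\max_i\deg g_i^2$ be an integer, and let $V$ be the space of polynomials of degree $\le(N_0+3)\gamma$. Apply Lemma 3.1.1 to $\alpha$ and to $\beta$, each with its own component. We obtain $\alpha',\beta'\in R^n$.

By (9), $\pi$ is a positive infinitesimal at both points. After a substitution $t\mapsto t^q$ in each of them, we have $\nu(\pi(\alpha'))=\nu(\pi(\beta'))=\gamma$. Taking $a=x_j^{2\gamma}$ in (9) shows that their coordinates have value $\ge-\frac12$. Since $g_i^2\ge\pi$ at $\alpha'$ for all $i$, condition (1) holds for $G=\{g_1,\dots,g_s\}$.

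Next we check $(*)$. Suppose that $\deg a\le N_0\gamma$ and $\nu(a(\alpha'))\le N_0\gamma$. Then $|a|>\pi^{N_0+1}$ at $\alpha'$, and hence at $\alpha$. By hypothesis $\pi^{N_0+1}\notin\langle\alpha,\beta\rangle$, so $a\notin\langle\alpha,\beta\rangle$ by convexity. Thus $a$ has the same non-zero sign at $\alpha$ and $\beta$, and hence at $\alpha'$ and $\beta'$.

Finally, truncate the coordinates of $\alpha'$ at an order so high that each element of $V$ changes by a series of value $>N_0\gamma$. This preserves (1), $(*)$ and the component containing $\alpha'$. Theorem 2.2.1 now shows that $\alpha'$ and $\beta'$ lie in the same component. Therefore so do $\alpha$ and $\beta$. $\Box$

### 3.2. Piecewise polynomial functions

The deduction below follows [Mad] and [LMSS1].

Proof of Theorem 0.1.6: Choose pairwise non-proportional irreducible polynomials $p_1,\dots,p_m$ such that $f$ agrees with a polynomial $f_C$ on each component $C$ of $\{p_1\cdots p_m\ne0\}$. By continuity, $f=f_C$ on the closure of $C$.

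Fix $\alpha,\beta\in\operatorname{Sper}A$. Choose components $C_\alpha$ and $C_\beta$ whose closures contain $\alpha$ and $\beta$ respectively, and let $f_\alpha,f_\beta$ be the corresponding polynomials. Apply Theorem 0.1.5 to those $p_i$ with $p_i^N\notin\langle\alpha,\beta\rangle$. It gives a component $U$ of the complement of their zeros which contains both $C_\alpha$ and $C_\beta$.

Removing a closed semi-algebraic set of codimension at least two does not disconnect $U$. So $C_\alpha$ and $C_\beta$ are linked by a chain of components in $U$, in which consecutive members $C,C'$ share a smooth $(n-1)$-dimensional piece of some $\{p_i=0\}$. This piece lies in $U$, so $p_i^N\in\langle\alpha,\beta\rangle$. The piece is Zariski dense in the hypersurface. Hence $p_i$ divides $f_C-f_{C'}$, and $p_i^N$ divides it if $f$ is of class $C^{N-1}$.

In case 1, this shows that $c=f_\alpha-f_\beta$ lies in $\langle\alpha,\beta\rangle$. In case 2, we get $f_\alpha-f_\beta=\sum a_ip_i$, the sum being over indices with $p_i^N\in\langle\alpha,\beta\rangle$. Then $c=(f_\alpha-f_\beta)^N$ lies in $\langle\alpha,\beta\rangle$, by convexity.

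In either case, write $c=\sum c_jk_j$ with $k_j(\alpha)\ge0\ge k_j(\beta)$, and put $q=\sum(1+c_j^2)k_j$. Then $q\ge|c|$ at $\alpha$ and $q\le0$ at $\beta$. Put $h=f_\beta+q$ in case 1 and $h=f_\beta+q^{1/N}$ in case 2. Then $h\ge f$ at $\alpha$ and $h\le f$ at $\beta$.

These conditions are constructible, and $\operatorname{Sper}A\times\operatorname{Sper}A$ is compact for the product of the constructible topologies. So there is a finite set $\mathcal H$ of such functions with the following property: for all $x,x'\in\mathbb R^n$, some $h\in\mathcal H$ satisfies $h(x)\ge f(x)$ and $h(x')\le f(x')$. It follows that
$$
f=\sup_{x\in\mathbb R^n}\ \inf\{h\in\mathcal H\mid h(x)\ge f(x)\}.
$$
Only finitely many subsets of $\mathcal H$ occur here, so the supremum is finite. $\Box$
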